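\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Hm}{\mathcal H^1}
\newcommand{\cS}{\mathcal S}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\osc}{osc}

\title[Besicovitch's problem: uniform bounds and metric spaces]{Besicovitch's $\frac12$ problem: the quantitative conjecture and general metric spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
De Lellis, Glaudo, Massaccesi and Vittone proposed a quantitative form of Besicovitch's $\frac12$ conjecture and proved it for densities above $\frac7{10}$. We prove it for all densities above $\frac12$, in the plane and more generally in Hilbert spaces and in $L^1$. Above the same threshold, the support of a measure with uniform density bounds lies, at every small scale, on a curve of controlled length. In an arbitrary metric space we obtain both results above $\frac9{14}$, and we show that a set of finite length with lower density larger than $\frac9{14}=0.6428\ldots$ almost everywhere is countably rectifiable. The previously published bound for metric spaces was $0.7265\ldots$. The proofs develop a merging argument of Wang and Zhao and do not require a computer.
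\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This note has two goals: to lower the density threshold for rectifiability in general metric spaces, and to prove the following conjecture. Throughout, $B_r(x)$ is an open ball.

\begin{conjecture}[{\cite[Conjecture 11.1]{DGMV}}]\label{c:quant}
Given $\sigma>\frac12$, one can find $\eps,\delta>0$ for which the following holds. Let $E\subset\R^2$ be compact and suppose that
\begin{itemize}
\item[(a)] $\Hm(E\cap U)\le(1+\eps)\diam U$ whenever $\diam U\le1$;
\item[(b)] $\Hm(E\cap B_r(x))\ge2\sigma r$ whenever $x\in E$ and $0<r\le1$.
\end{itemize}
Then distinct connected components of $E$ have distance at least $\delta$, and $E$ is a finite union of disjoint Jordan curves.
\end{conjecture}

This is a uniform counterpart of Besicovitch's $\frac12$ problem, which we now recall. For a metric space $(X,d)$, let $\bar\sigma(X)$ be the infimum of the numbers $\sigma$ such that every Borel set $E\subset X$ with $\Hm(E)<\infty$ and
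\[
\Theta^1_*(E,x):=\liminf_{r\downarrow0}\frac{\Hm(E\cap B_r(x))}{2r}\ge\sigma\qquad\text{for $\Hm$-a.e. }x\in E
\]
is countably $1$-rectifiable. The main theorem of \cite{DGMV} is the bound $\bar\sigma(\R^2)\le0.7$, and its computer-assisted proof also gives Conjecture \ref{c:quant} for $\sigma>0.7$. Our results cover two situations.

\begin{definition}\label{d:adm}
The pair $(X,\sigma)$ is \emph{admissible} in either of these cases:
\begin{itemize}
\item[(L)] every finite subset of $X$ embeds isometrically in $L^1$, and $\frac12<\sigma\le1$;
\item[(M)] $X$ is an arbitrary metric space and $\frac9{14}<\sigma\le1$.
\end{itemize}
\end{definition}

Case (L) includes every Hilbert space, as one sees by mapping a vector to a suitable multiple of its scalar product with a standard Gaussian. All constants below depend only on $\sigma$ and on the case.

\begin{theorem}\label{t:loops}
Let $(X,\sigma)$ be admissible. There is $\eps>0$ such that every compact set $E\subset X$ satisfying {\rm(a)} and {\rm(b)} is a finite union of Jordan curves with mutual distances at least $\frac25$. Each subarc of length at most $1$ is at most $\frac{1+\eps}{1-\eps}$ times as long as its chord. In case {\rm(L)} one can take $\eps=\frac{2\sigma-1}{10}$.

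In particular, Conjecture \ref{c:quant} is true.
\end{theorem}

\begin{theorem}\label{t:metric}
For every metric space $X$ we have $\bar\sigma(X)\le\frac9{14}=0.64285\ldots$.
\end{theorem}

Besicovitch raised the problem in \cite{B1} and proved $\bar\sigma(\R^2)\le\frac34$ in \cite{B2}. An example of his, analyzed by Dickinson \cite{Di}, gives $\bar\sigma(\R^2)\ge\frac12$. Preiss and Ti\v{s}er \cite{PT} obtained $\bar\sigma(X)\le0.73186\ldots$ for all metric spaces. Schechter refined this to $0.72655\ldots$ (see \cite[Theorem 4.3]{DGMV}), which is the best published bound in this generality that we know of. After \cite{DGMV}, and after further numerical improvements surveyed in \cite{WZ}, Wang and Zhao \cite{WZ} recently solved Besicovitch's problem: $\bar\sigma(H)\le\frac12$ for every Hilbert space $H$. Their theorem shows that the set in Conjecture \ref{c:quant} is rectifiable, but it does not say that this set has no small gaps.

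When the upper bound in (a) is only known to be smaller than the lower bound in (b), we still get a uniform conclusion. In the next statement, and in the rest of the note, curves take values in a Banach space which contains $X$ isometrically.

\begin{theorem}\label{t:curve}
Let $(X,\sigma)$ be admissible and let $\mu$ be a Borel measure concentrated on a closed set $K\subset X$. Suppose that $\mu(U)\le\diam U$ whenever $\diam U\le1$, and that $\mu(B_r(x))\ge2\sigma r$ for $x\in K$ and $0<r\le1$. Then, for $x\in K$ and $0<R\le\frac18$, the set $K\cap B_R(x)$ is contained in a curve of length at most $C(\sigma)R$.
\end{theorem}

Our starting point is an idea of Wang and Zhao. They split a set into finitely many pieces and draw arrows from a diametral pair of each piece to nearby pieces. They then show that merging a minimal family with a single exit decreases the total Gaussian width \cite[Lemma 3.3]{WZ}. The blocks of Section \ref{s:blocks} and inequality \eqref{e:cut} are theirs. The comparison of sums of radii with diameters in Lemma \ref{l:pack} is in the spirit of the objective function of \cite{DGMV}. We add three ingredients.
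\begin{enumerate}
\item We merge pieces of a finite net, starting from single points, and pay for the arrows with the decrease of a potential. This gives Theorem \ref{t:curve}.
\item Under (a), a suitable initial partition leaves almost nothing to gain, so that pieces can never become large. This gives Theorem \ref{t:loops}.
\item In a general metric space we use the diameter in place of the width. The gain then comes from two disjoint paths of arrows and from a careful choice of the points where arrows start. This gives the threshold $\frac9{14}$.
\end{enumerate}

Let us also say what is sharp and what is not. Theorem \ref{t:loops} fails for $\sigma=\frac12$ by \cite[Proposition 11.3]{DGMV}. Theorem \ref{t:curve} fails for $\sigma=\frac12$ in $\ell^1$, because of Bate's purely unrectifiable set in which every ball of radius $r$ has measure $r$ \cite{Ba}. In case (L) the order of magnitude of $\eps$ is optimal, since $\eps>2\sigma-1$ is impossible (Proposition \ref{p:example}), but we do not find the best constant. Finally, we do not determine $\sup_X\bar\sigma(X)$, and we have no reason to think that it equals $\frac9{14}$.

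\section{Nets, packings and blocks}\label{s:blocks}

In this section we introduce the finite objects used in all the proofs.

\subsection{Nets}
Consider a Borel set $K\subset X$, a finite Borel measure $\mu$ concentrated on $K$, a nonempty bounded set $G\subset K$, and numbers $r_0>0$ and $L>\frac{108}{2\sigma-1}$. We assume that
\begin{itemize}
\item[(D1)] $\mu(U)\le\diam U$ for every Borel set $U$;
\item[(D2)] $\mu(B_r(x))\ge2\sigma r$ if $0<r\le r_0$, $x\in K$ and $\dist(x,G)\le\min\{Lr,2r_0\}$.
\end{itemize}
On a first reading one may take $G=K$. Given $0<\tau\le r_0$, set
\[
\ell(x):=\max\{\tau,L^{-1}\dist(x,G)\},\qquad K':=\{x\in K:\dist(x,G)\le2r_0\}.
\]
A \emph{net} is a finite set $N\subset K'$ such that $\dist(y,N)\le3\ell(y)$ for all $y\in K'$. For a nonempty $A\subset N$ we write
\[
D(A):=\diam A,\qquad \ell(A):=\min_A\ell,\qquad w(A):=D(A)+L\ell(A),
\]
and $\rho_A(x):=\dist(x,N\setminus A)$. We call $A$ \emph{active} if $w(A)\le r_0$.

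\subsection{Packings}
A \emph{packing} of $A$ consists of at most four points $x_i\in A$ and radii $r_i$ with
\[
0\le r_i\le\rho_A(x_i),\qquad r_i+r_j\le d(x_i,x_j)\quad(i\ne j).
\]
Its \emph{size} is $\sum r_i$ and its \emph{trace} is $A\cap\bigcup B_{r_i}(x_i)$. We put $\eta:=108/L$, so that $\eta<2\sigma-1$.

\begin{lemma}\label{l:pack}
Let $A$ be active. Every packing of $A$, with size $R$ and trace $T$, satisfies $R<w(A)$ and
\begin{equation}\label{e:pack}
2\sigma R\le\diam T+\eta\,w(A).
\end{equation}
In particular $\rho_A<w(A)$ on $A$, and $A\ne N$.
\end{lemma}

\begin{proof}
Write $w=w(A)$ and $\lambda=6w/L$, and suppose first that $R\le w$. A point $y\in K\cap B_{r_i}(x_i)$ satisfies $\dist(y,G)\le L\ell(A)+D(A)+w=2w$. Hence $y\in K'$ and $3\ell(y)\le\lambda$.

Let $U$ be the union of the disjoint sets $K\cap B_{r_i-\lambda}(x_i)$ over the indices with $r_i\ge2\lambda$. By (D2), $\mu(U)\ge2\sigma(R-8\lambda)$. Each point of $U$ is within distance $\lambda$ of a point of $N$ lying in some $B_{r_i}(x_i)$, and this point belongs to $T$ because $r_i\le\rho_A(x_i)$. So (D1) gives $\mu(U)\le\diam T+2\lambda$. Since $\sigma\le1$ and $18\lambda=\eta w$, we obtain \eqref{e:pack}.

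This inequality excludes $R=w$. A packing of larger size could be shrunk to one of size $w$, so $R<w$ always holds.
\end{proof}

\subsection{Blocks}
Suppose that each active set $A$ has been given a nonempty finite list of points of $A$, its \emph{ports}. For each port $u$ choose $u'\in N\setminus A$ with $d(u,u')=\rho_A(u)$.

Given a partition of $N$ into \emph{pieces}, each port $u$ of an active piece $A$ defines an \emph{arrow} from $A$ to the piece containing $u'$. Its length $d(u,u')$ is less than $w(A)$. The \emph{exits} of a family of active pieces are the pieces outside the family which receive an arrow from it.

\begin{definition}
A \emph{block} is a nonempty family $\cS$ of active pieces which has at most one exit and is minimal with these properties.
\end{definition}

\begin{lemma}\label{l:block}
A block $\cS$ has exactly one exit $Z$, and from every $A\in\cS$ there is a directed path to $Z$. This path can be chosen to avoid any given $P\in\cS\setminus\{A\}$.
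\end{lemma}

\begin{proof}
If $\cS$ had no exit, it would have at least two pieces, and removing one of them would contradict minimality. The remaining claims are clear if $\cS$ has one piece. Otherwise, the pieces which can be reached from $A$ within $\cS\setminus\{P\}$ form a proper subfamily. It has at least two exits, and these must be $P$ and $Z$.
\end{proof}

Let $\cS'$ be either $\cS$ or $\cS\setminus\{P\}$. For each $A\in\cS'$ select the first arrow of a shortest path to $Z$ within $\cS'\cup\{Z\}$. The selected arrows form a tree on $\cS'\cup\{Z\}$, and therefore
\begin{equation}\label{e:tree}
D\Big(Z\cup\bigcup\cS'\Big)\le D(Z)+2\sum_{A\in\cS'}w(A).
\end{equation}
To \emph{merge} the block means to replace $Z$ and the pieces of $\cS$ with the single piece $\widehat\cS:=Z\cup\bigcup\cS$. Note that $\ell(\widehat\cS)\le\ell(Z)$.

\section{The merging inequality}

The theorems of the introduction all follow from the next statement.

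\begin{theorem}\label{t:merge}
Let $(X,\sigma)$ be admissible. There are $L$ and $\kappa>0$ with the following property. If {\rm(D1)} and {\rm(D2)} hold with this $L$ and $N$ is a net, one can choose the ports, and a function $\Phi$ on the nonempty subsets of $N$, so that:
\begin{itemize}
\item[(i)] $D(A)\le\Phi(A)\le\sum_kd(x_k,x_{k+1})$ for every enumeration $(x_k)$ of $A$;
\item[(ii)] for every partition of $N$ and every block $\cS$ with exit $Z$, the function $\Psi(A):=\Phi(A)+L\ell(A)$ satisfies
\begin{equation}\label{e:merge}
\Psi(\widehat\cS)\le\Psi(Z)+\sum_{A\in\cS}\big(\Psi(A)-\kappa\,w(A)\big).
\end{equation}
\end{itemize}
In case {\rm(L)}, any positive $\kappa<\frac12(1-\frac1{2\sigma})$ is allowed, with $L=L(\sigma,\kappa)$.
\end{theorem}

We treat case (L) here, following \cite[Lemma 3.3]{WZ}. Case (M) occupies Sections \ref{s:ports} and \ref{s:metric}, and the applications are in Sections \ref{s:curves} and \ref{s:loops}.

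\begin{proof}[Proof of Theorem \ref{t:merge} in case {\rm(L)}]
Embed $N$ in $L^1$ and write $|a-b|=\int_\R|\mathbf 1_{a>t}-\mathbf 1_{b>t}|\,dt$. This produces weights $c_h\ge0$, indexed by the functions $h:N\to\{0,1\}$, such that $d(x,y)=\sum_hc_h|h(x)-h(y)|$ on $N$. The function $\Phi(A):=\sum_hc_h\osc_Ah$ satisfies (i). As the two ports of $A$ we take points $p,q$ with $d(p,q)=D(A)$; they coincide if $A$ is a singleton.

\smallskip\noindent\textbf{Step 1:} The arrows are short. We claim that, for $L$ large,
\begin{equation}\label{e:short}
\rho_A(p)+\rho_A(q)\le(1-2\kappa)\,w(A).
\end{equation}
If the left-hand side is at most $D(A)$, it is the size of a packing, and \eqref{e:pack} bounds it by $\frac{1+\eta}{2\sigma}w(A)$. Otherwise there is a packing of size $D(A)$ centered at $p$ and $q$, so $(2\sigma-1)D(A)\le\eta w(A)$. Using one ball at a time, we then bound the left-hand side by
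\[
2\big(D(A)+\eta w(A)\big)\le\tfrac{4\sigma}{2\sigma-1}\,\eta\,w(A).
\]
As $1-2\kappa>\frac1{2\sigma}$, both bounds imply \eqref{e:short} for small $\eta$.

\smallskip\noindent\textbf{Step 2:} A single function $h$. For $A\in\cS$ with ports $p,q$, set
\[
e(A):=2\osc_Ah-|h(p)-h(q)|+|h(p)-h(p')|+|h(q)-h(q')|\ge0.
\]
We claim that
\begin{equation}\label{e:cut}
2\osc_{\widehat\cS}h\le2\osc_Zh+\sum_{A\in\cS}e(A).
\end{equation}
We may assume that $h=0$ on $Z$ and that $h$ is not constant on $\widehat\cS$; we must then show that $\sum e(A)\ge2$. Call a piece \emph{split} if $h$ is not constant on it. A split piece contributes at least $1$, and any other piece contributes the number of its arrows along which $h$ changes. Let $\mathcal T$ be the family of pieces of $\cS$ on which $h\equiv1$.

If $\mathcal T=\emptyset$, we may assume that exactly one piece $A$ is split. Either $h(p)=h(q)$, or $h$ changes along the arrow starting at the port where $h=1$. In both cases $e(A)\ge2$.

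If $\emptyset\ne\mathcal T\ne\cS$, then $\mathcal T$ has two exits. Each of them is split or is reached by an arrow along which $h$ changes.

If $\mathcal T=\cS$, at least two arrows go from $\cS$ to $Z$. This is clear when $\cS$ has one piece and follows from Lemma \ref{l:block} otherwise. Thus \eqref{e:cut} holds.

\smallskip\noindent\textbf{Step 3:} Conclusion. Sum \eqref{e:cut} with weights $c_h/2$ and use \eqref{e:short}:
\[
\Phi(\widehat\cS)\le\Phi(Z)+\sum_{A\in\cS}\Big(\Phi(A)-\tfrac12D(A)+\tfrac12w(A)-\kappa w(A)\Big).
\]
Since $w(A)-D(A)=L\ell(A)$ and $\ell(\widehat\cS)\le\ell(Z)$, this implies \eqref{e:merge}.
\end{proof}

\section{The choice of ports in a general metric space}\label{s:ports}

Assume now that $\sigma>\frac9{14}$. Let $A$ be active, write $\rho=\rho_A$, and rescale the metric so that $w(A)=81$. The reason for this normalization is that $\frac{81}{63}=\frac{63}{49}=2\cdot\frac9{14}$. Two points of $A$ form a \emph{far pair} if their distance is at least $63$. By Lemma \ref{l:pack} we can fix $L$ and $\theta\in(0,1]$, depending only on $\sigma$, so that
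\begin{itemize}
\item[(P1)] every packing of $A$ has size at most $63-\theta$;
\item[(P2)] the trace of every packing of size at least $49$ contains a far pair.
\end{itemize}
It follows from (P1) that
\begin{equation}\label{e:far}
\rho(a)+\rho(b)\le63-\theta\qquad\text{for every far pair }a,b.
\end{equation}
For a set of ports $F\subset A$ define
\[
\beta(y,v):=d(y,v)+\rho(v),\qquad \alpha(y):=\min_{v\in F}\beta(y,v).
\]
Thus $\beta(y,v)$ bounds the cost of leaving $A$ from $y$ through $v$. We need enough ports to make $\alpha$ small, but no port which makes $\beta$ too large.

\begin{lemma}\label{l:ports}
There is a nonempty set $F\subset A$ such that:
\begin{itemize}
\item[(i)] $\rho\le49$ on $F$, and hence $\beta(y,v)\le130$ for $y\in A$ and $v\in F$;
\item[(ii)] $81\,\alpha(y)+49\,\beta(y,v)\le10528$ for $y\in A$ and $v\in F$;
\item[(iii)] if $F$ contains no far pair, then $\alpha(x)+\alpha(y)\le77$ for every far pair $x,y$.
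\end{itemize}
\end{lemma}

What matters in (ii) is that $10528<10530=81\cdot130$.

\begin{proof}
Call a point \emph{cheap} if $\rho\le41.5$ there, and \emph{deep} if $\rho>49$. Let $m$ be the largest value of $\min\{\rho(a),\rho(b)\}$ over all far pairs, with $m=0$ if there are none. By \eqref{e:far}, $m<31.5$. Define $F$ as follows.
\begin{itemize}
\item If $m\le21.5$, it consists of all points which are not deep.
\item If $m>21.5$, it consists of the cheap points, and of the points $v$ which are not deep and satisfy $\beta(v,c)>63$ for every cheap $c$.
\end{itemize}
If there is a far pair, there is a cheap point. If there is none, no point is deep by (P2). So $F\ne\emptyset$, and (i) holds.

Let $y$ be deep. By (P2), the ball $B_{49}(y)$ contains a point where $\rho\le m$, so
\begin{equation}\label{e:a1}
\alpha(y)\le49+m.
\end{equation}
If in addition $v\in F$, $d(y,v)\ge49$ and $\rho(v)\ge m$, then
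\begin{equation}\label{e:a2}
\alpha(y)\le49+2m-\rho(v).
\end{equation}
Indeed, use the radius $\rho(v)-m$ at $v$ and the radius $49-\rho(v)+m$ at $y$. The trace contains a point where $\rho\le m$. Since $\rho$ is $1$-Lipschitz, this point is not in the open ball around $v$, so it is in the ball around $y$.

To prove (iii), suppose that $F$ contains no far pair. If $m>21.5$, a far pair realizing $m$ would consist of cheap points, so $m\le21.5$. Every far pair therefore consists of a deep point $x$ and a point $y$ with $\rho(y)<14$. Hence $m<14$, and $\alpha(x)+\alpha(y)\le63+14$ by \eqref{e:a1}.

We turn to (ii). Fix $y\in A$ and $v\in F$, and abbreviate $\alpha=\alpha(y)$, $\beta=\beta(y,v)$, $d=d(y,v)$ and $Q=81\alpha+49\beta$. We have $Q\le10528$ as soon as $\alpha$ and $\beta$ obey the bounds in one column of this table:
\[
\begin{array}{c|cccccc}
\alpha\le&49&57&63&70.5&72.5&224/3\\
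\beta\le&130&112&104.5&98&95&91\\ \hline
Q\le&10339&10105&10223.5&10512.5&10527.5&10507
\end{array}
\]
By the first column we may assume $\alpha>49$. In particular $y\notin F$.

\smallskip\noindent\textbf{Case 1:} $m\le21.5$. Then $y$ is deep and $\alpha\le70.5$, so we may assume $\beta>98$. This forces $d>49$. The pair $y,v$ is not far, since otherwise $\rho(v)<14$ and $\beta<95$. So $d<63$, which gives $\beta<112$ and $\rho(v)>35$. Now \eqref{e:a2} yields $\alpha<57$, and the second column applies.

\smallskip
From now on $m>21.5$. Fix a far pair $a,b$ realizing $m$. At both points $m\le\rho<63-m$, so both are cheap. The point $y$ is not cheap. By (P1), the radii $m,m,63-2m$ at $a,b,y$ do not form a packing. Hence $y$ is within distance $63-m$ of $a$ or of $b$, and
\begin{equation}\label{e:a3}
\alpha\le126-2m.
\end{equation}
Since $y\notin F$, either $\alpha\le63$ or $y$ is deep. In the latter case \eqref{e:a1} and \eqref{e:a3} give $3\alpha\le224$. By the last column we may therefore assume $\beta>91$.

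\smallskip\noindent\textbf{Case 2:} $m>21.5$ and $v$ is not cheap. Recall that $\beta(v,c)>63$ for every cheap $c$.

Suppose that $d\ge49$, and use the radii $17.5$ at $y$ and $31.5$ at $v$. Neither open ball contains a far pair, so by (P2) there is a far pair with $a'\in B_{17.5}(y)$ and $b'\in B_{31.5}(v)$. As $\rho(a')>24$, the point $b'$ is cheap. Thus $\beta(v,b')>63$, whence $\rho(b')>31.5$ and $\rho(a')<31.5$. This gives $\alpha\le49$, contrary to our assumption.

So $d<49$ and $\beta<98$, and we may assume $\alpha>70.5$. Moreover $d>42$, because $\beta>91$. For $c\in\{a,b\}$ we now know that $21.5<\rho(c)<41.5$ and that $d(y,c)$ and $d(v,c)$ both exceed $63-\rho(c)$. The radii $20$ at $y$ and $v$, together with $43-\rho(c)$ at $c=a,b$, therefore form a packing. Its size is $126-\rho(a)-\rho(b)>63$, contradicting (P1).

\smallskip\noindent\textbf{Case 3:} $m>21.5$, $v$ is cheap and $d<63$. Here $\beta<104.5$, so we may assume $\alpha>63$. Then $y$ is deep. From $\beta>91$ we get $d>49$ and $\rho(v)>28$. We claim that
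\[
2\alpha\le175-\rho(v).
\]
If $\rho(v)\ge m$, this is the sum of \eqref{e:a2} and \eqref{e:a3}. Otherwise \eqref{e:a3} gives $2\alpha\le252-4\rho(v)$, which is stronger because $\rho(v)>28$. Consequently
\[
Q\le40.5\,(175-\rho(v))+49\,(63+\rho(v))=10174.5+8.5\,\rho(v)\le10527.25.
\]

\smallskip\noindent\textbf{Case 4:} $m>21.5$, $v$ is cheap and $d\ge63$. By \eqref{e:far} we have $\rho(v)<21.5$ and $\beta<102.5$. So we may again assume that $\alpha>63$ and $y$ is deep. Then $\rho(v)<14$ and $\beta<95$, and we may assume $\alpha>72.5$. From $\beta>91$ we get $\rho(v)>10$ and $d>77>\alpha$.

Take a far pair $a',b'$ in $B_{49}(y)$. The point with the smaller value of $\rho$ is cheap, so this value is at least $\alpha-49$. By \eqref{e:far}, both points $c\in\{a',b'\}$ satisfy $\alpha-49\le\rho(c)\le112-\alpha$. In particular both are cheap, and
\[
d(y,c)\ge\alpha-\rho(c)\ge2\alpha-112,\qquad d(v,c)\ge d-49.
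\]
Hence we obtain a packing by taking the radii $\alpha-49$ at $a'$ and $b'$, $\alpha-63$ at $y$, and $r:=\min\{\rho(v),d-\alpha\}$ at $v$. By (P1), $3\alpha+r<224$. Thus $r<6.5$, which forces $r=d-\alpha$. It follows that $\beta<d+14<238-2\alpha$, and finally $Q<11662-17\alpha<10430$.
\end{proof}

\section{Proof of Theorem \ref{t:merge} in a general metric space}\label{s:metric}

We take $\Phi=D$, so that $\Psi=w$, and we use the ports of Lemma \ref{l:ports}. Set $M:=\frac{130}{81}$ and $\kappa_0:=\frac1{10530}$. In the original scale, for a point $y$ and a port $v$ of an active set $A$, the lemma says that
\begin{equation}\label{e:costs}
d(y,v')\le\beta(y,v)\le Mw(A),\qquad \frac{\alpha(y)+(M-1)\beta(y,v)}{M}\le(1-2\kappa_0)\,w(A).
\end{equation}
Let $\cS$ be a block with exit $Z$. With $\kappa:=\kappa_0\theta/244$, we shall prove
\begin{equation}\label{e:goal}
D(\widehat\cS)\le D(Z)+(1-\kappa)\sum_{A\in\cS}w(A),
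\end{equation}
which implies \eqref{e:merge}.

\smallskip\noindent\textbf{Step 1:} Two paths. Let $f:N\to\R$ be $1$-Lipschitz and let $t\ge\max_Zf$. We claim that
\begin{equation}\label{e:height}
H:=\max_{\widehat\cS}f-t\le(1-\kappa_0)\sum\big\{w(A):A\in\cS,\ \max\nolimits_Af>t\big\}.
\end{equation}
Assume $H>0$, and let the maximum be attained at $x\in A_1\in\cS$. Choose a port $v_1$ of $A_1$ with $\beta(x,v_1)=\alpha(x)$.

In the directed graph on $\cS\cup\{Z\}$, replace $A_1$ with two sources having no incoming arrows. The first source keeps only the arrow of $v_1$, and the second keeps all the arrows leaving $A_1$. By Lemma \ref{l:block}, if any one vertex other than $Z$ is deleted, some remaining source is still joined to $Z$. By Menger's theorem there are simple paths from the two sources to $Z$ which meet only at $Z$. The first starts with the arrow of $v_1$, and the second with the arrow of some port $v_2$ of $A_1$.

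Follow the $j$-th path until, for the first time, an arrow ends at a point where $f\le t$. Let $W_j$ be the sum of $w$ over the pieces entered before that moment. All these pieces appear in \eqref{e:height}. They are different from $A_1$, and no piece is counted for both paths. By \eqref{e:costs},
\[
H\le\alpha(x)+MW_1,\qquad H\le\beta(x,v_2)+MW_2.
\]
Take the convex combination with weights $(1-\kappa_0)/M$ and $(M-1+\kappa_0)/M$. Using \eqref{e:costs} again, we find
\[
H\le(1-2\kappa_0)w(A_1)+\kappa_0w(A_1)+(1-\kappa_0)W_1+(M-1+\kappa_0)W_2.
\]
Since $M-1+\kappa_0\le1-\kappa_0$, this proves \eqref{e:height}.

\smallskip\noindent\textbf{Step 2:} Both ends. Let $f$ be the distance from one point of a diametral pair of $\widehat\cS$, so that $\osc_{\widehat\cS}f=D(\widehat\cS)$. Write $I(A):=[\min_Af,\max_Af]$. Among the pieces of $\cS\cup\{Z\}$ whose interval contains $I(Z)$, choose a piece $J$ with the longest interval.

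Apply \eqref{e:height} to $f$ with $t=\max_Jf$, and to $-f$ with $t=-\min_Jf$. The piece $J$ appears in neither sum, and by maximality no piece appears in both. Therefore
\begin{equation}\label{e:ref}
D(\widehat\cS)\le D(J)+(1-\kappa_0)\sum_{A\in\cS\setminus\{J\}}w(A).
\end{equation}
If $J=Z$, we have proved \eqref{e:goal}.

\smallskip\noindent\textbf{Step 3:} The case $J\in\cS$. Rescale so that $w(J)=81$, and put
\[
\Sigma:=D(Z)+\sum_{A\in\cS\setminus\{J\}}w(A).
\]
It is enough to show that $D(\widehat\cS)\le(1-\kappa)(81+\Sigma)$. If $\Sigma\ge\theta/3$, this follows from \eqref{e:ref}, since then $\kappa_0\Sigma\ge\kappa(81+\Sigma)$.

Suppose that $\Sigma<\theta/3$. By \eqref{e:tree}, the set $\widehat\cS\setminus J$ has diameter at most $2\Sigma<\theta$, and all the arrows of $J$ end in it. In view of \eqref{e:far}, no two ports of $J$ form a far pair. By Lemma \ref{l:ports}(iii), each far pair $x,y$ of $J$ satisfies $d(x,y)\le\alpha(x)+\alpha(y)+2\Sigma\le77+2\Sigma$. Hence $D(J)\le77+2\Sigma$, and \eqref{e:ref} gives $D(\widehat\cS)\le77+3\Sigma\le78$. This completes the proof of Theorem \ref{t:merge}. \qed

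\section{Proof of Theorems \ref{t:metric} and \ref{t:curve}}\label{s:curves}

Both theorems are consequences of the following length estimate.

\begin{proposition}\label{p:curve}
Let $(X,\sigma)$ be admissible and assume {\rm(D1)} and {\rm(D2)}, with $L$ as in Theorem \ref{t:merge}. Then $G$ is contained in a curve of length at most
\[
C(\sigma)\,\mu(K)\Big(1+\frac{\diam G}{r_0}\Big).
\]
\end{proposition}

\begin{proof}
Fix $\tau\in(0,r_0]$. Let $N\subset K'$ be maximal with the property that $d(x,x')\ge\ell(x)+\ell(x')$ for distinct $x,x'\in N$. The balls $B_{\ell(x)}(x)$ are disjoint, so (D2) gives $\sum_{x\in N}\ell(x)\le\mu(K)$. In particular $N$ is finite. As $\ell$ is $\frac1L$-Lipschitz, maximality shows that $N$ is a net. Since $\ell=\tau$ on $G$ and $\tau$ is arbitrary, $G$ is totally bounded.

Start from the partition of $N$ into singletons, for which $\sum\Psi\le L\mu(K)$. Merge blocks until none is left. At each merge, add the arrows of the tree used in \eqref{e:tree} to a graph with vertex set $N$. In this way every piece stays connected in the graph. The new edges have total length at most $\sum_{A\in\cS}w(A)$, while by \eqref{e:merge} the quantity $\sum\Psi$ drops by at least $\kappa$ times this sum. So all merges together add length at most $L\mu(K)/\kappa$.

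In the final partition we have $\sum w\le\sum\Psi\le L\mu(K)$. From each active piece there is a directed path to an inactive one. Otherwise the pieces reachable from it would form a family without exits, and this family would contain a block. Adding one arrow for each active piece, we connect all of them to inactive pieces at a cost of at most $L\mu(K)$. There are at most $L\mu(K)/r_0$ inactive pieces, and we join them by edges of length at most $\diam G+4r_0$. We have thus built a connected graph on $N$ of length at most
\[
\Lambda:=L\mu(K)\Big(\frac1\kappa+5+\frac{\diam G}{r_0}\Big).
\]

Each point of $G$ is within $3\tau$ of $N$. Traversing a spanning tree twice and letting $\tau\downarrow0$, we see that every finite subset of $G$ is the vertex set of a polygonal path of length at most $2\Lambda$. These paths lie in the closed convex hull of $G$, which is compact. Take increasing finite subsets with dense union and apply the Arzel\`a--Ascoli theorem.
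\end{proof}

\begin{proof}[Proof of Theorem \ref{t:curve}]
Replace $K$ and $\mu$ with their restrictions to $B_{4R}(x)$, and apply Proposition \ref{p:curve} with $G=K\cap B_R(x)$ and $r_0=R$. The total mass is at most $8R$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:metric}]
Let $E$ be Borel with $\Hm(E)<\infty$ and $\Theta^1_*(E,\cdot)>\frac9{14}$ almost everywhere. We use two standard density theorems \cite[2.10.18--2.10.19]{Fe}.
\begin{itemize}
\item For a.e.\ $x\in E$, the upper limit of $\Hm(E\cap U)/\diam U$, as $\diam U\to0$ with $x\in U$, is at most $1$.
\item If $K\subset E$ is Borel, then $\Hm((E\setminus K)\cap B_r(x))=o(r)$ for a.e.\ $x\in K$.
\end{itemize}
If $E$ is not countably rectifiable, it has a purely unrectifiable Borel subset of positive measure. Within this subset we can find a Borel set $K$ of positive measure, and numbers $\sigma\in(\frac9{14},1]$ and $\eps,r_1>0$, such that
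\begin{align*}
\Hm(K\cap U)&\le(1+\eps)\diam U&&\text{for all }U,\\
\Hm(E\cap B_r(x))&\ge2(1+2\eps)\sigma r&&\text{for }x\in K,\ r\le r_1.
\end{align*}
(For the first property we take $K$ of small diameter.) Let $L=L(\sigma)$. There are a Borel set $G\subset K$ of positive measure and $r_0\le r_1$ such that
\[
\Hm\big((E\setminus K)\cap B_{(L+2)r}(g)\big)\le\eps r\qquad\text{for }g\in G,\ r\le r_0.
\]
If $\dist(x,G)\le Lr$, then $B_r(x)\subset B_{(L+2)r}(g)$ for some $g\in G$. Hence the restriction of $(1+\eps)^{-1}\Hm$ to $K$ satisfies (D1) and (D2). By Proposition \ref{p:curve}, $G$ lies on a curve of finite length, which is a contradiction.
\end{proof}

In case (L) the same lines give the threshold $\frac12$. For Hilbert spaces this is the theorem of \cite{WZ}.

\section{Proof of Theorem \ref{t:loops}}\label{s:loops}

We choose $\eps\le\frac{2\sigma-1}{10}$ and $\sigma'\le\frac\sigma{1+\eps}$ so that $(X,\sigma')$ is admissible and the constant $\kappa$ of Theorem \ref{t:merge} for $\sigma'$ satisfies
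\begin{equation}\label{e:eps}
2\eps<\kappa.
\end{equation}
In case (M) we first fix $\sigma'\in(\frac9{14},\sigma)$ and then take $\eps$ small. In case (L) we take $\eps=\frac{2\sigma-1}{10}$ and $\sigma'=\frac\sigma{1+\eps}$. Here \eqref{e:eps} can be arranged provided that $4\eps<1-\frac{1+\eps}{2\sigma}$, which holds because $8\sigma+1<10$.

The heart of the proof is the following lemma.

\begin{lemma}\label{l:clopen}
No nonempty set $K\subset E$ with $\diam K\le1$ is both open and closed in $E$.
\end{lemma}

\begin{proof}
Suppose that $K$ is such a set, and let $\mu$ be the restriction of $(1+\eps)^{-1}\Hm$ to $K$. Then (D1) and (D2) hold for $\sigma'$, with $G=K$ and $r_0=\min\{1,\dist(K,E\setminus K)\}$. In particular $\ell\equiv\tau$. Let $\xi\in(0,1)$ be a small number.

\smallskip\noindent\textbf{Step 1:} An efficient initial partition. By Proposition \ref{p:curve}, $K$ lies on a curve $\gamma$ of finite length, which we parametrize by arc length. Let $T$ be the Borel set of times at which $\gamma$ visits a point of $K$ for the first time. Then $\gamma:T\to K$ is a bijection. By the area formula \cite{Ki}, it carries Lebesgue measure to $\Hm$.

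Lebesgue's density theorem and Vitali's covering theorem give disjoint intervals $J_1,\dots,J_n$ such that the disjoint sets $C_k:=\gamma(T\cap J_k)$ satisfy
\[
0<|J_k|\le\xi,\qquad |J_k|\le(1+\xi)\Hm(C_k),\qquad \Hm\Big(K\setminus\bigcup_kC_k\Big)\le\xi.
\]
Fix $\tau\le\min\{r_0,\frac\xi{nL}\}$. For $1\le k\le n$ let $N_k$ be a finite $\tau$-dense subset of $C_k$. Let $N_0$ be a maximal $2\tau$-separated subset of $\{x\in K:\dist(x,\bigcup_kC_k)\ge\tau\}$. The balls of radius $\tau$ centered in $N_0$ are disjoint and miss every $C_k$, so (b) gives $\tau\,\#N_0\le\xi$.

The set $N:=N_0\cup\dots\cup N_n$ is a net. As initial pieces we take $N_1,\dots,N_n$ and the singletons of $N_0$. Each of them has $w\le2\xi$, and $\Phi(N_k)\le|J_k|$ by Theorem \ref{t:merge}(i).

If $A$ is a union of initial pieces, let $\Psi_0(A)$ be the sum of $\Psi$ over those pieces. The union of the sets $C_k$ with $N_k\subset A$ has diameter at most $\min\{1,D(A)+2\tau\}$. So (a) yields
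\begin{equation}\label{e:tight}
\begin{aligned}
\Psi_0(A)&\le(1+\xi)(1+\eps)(D(A)+2\tau)+L\tau(n+\#N_0)\\
&\le(1+\eps)D(A)+(L+11)\xi.
\end{aligned}
\end{equation}

\smallskip\noindent\textbf{Step 2:} Pieces remain small. Merge blocks as long as possible, and put $g(A):=\Psi_0(A)-\Psi(A)$. Every piece which appears in this process satisfies
\begin{equation}\label{e:growth}
g(A)\ge0,\qquad w(A)\le2\xi+\frac2\kappa\,g(A).
\end{equation}
Indeed, this is true for the initial pieces. It persists under a merge because \eqref{e:merge} and \eqref{e:tree} give
\[
g(\widehat\cS)\ge g(Z)+\kappa\sum_{A\in\cS}w(A),\qquad w(\widehat\cS)\le w(Z)+2\sum_{A\in\cS}w(A).
\]
On the other hand $\Psi(A)\ge D(A)$, so \eqref{e:tight} implies $g(A)\le\eps w(A)+(L+11)\xi$. Inserting this in \eqref{e:growth}, we get
\[
\Big(1-\frac{2\eps}\kappa\Big)w(A)\le\Big(2+\frac{2(L+11)}\kappa\Big)\xi.
\]
By \eqref{e:eps}, if $\xi$ is small enough then all pieces are active at all times. The whole partition is then a family of active pieces without exits, so it contains a block, and the process never stops. This is absurd, since each merge lowers the number of pieces.
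\end{proof}

\begin{proof}[Proof of Theorem \ref{t:loops}]
A component of the compact set $E$ is the intersection of the relatively open and closed sets which contain it. If its diameter were less than $1$, compactness would produce a set excluded by Lemma \ref{l:clopen}. So every component has diameter, and hence length, at least $1$. As $\Hm(E)<\infty$ by (a), there are finitely many components.

Each component is a continuum of finite length, hence a continuous image of an interval \cite{AO}. It contains no simple triod: three arcs of length $l\le\frac12$ which share only a common endpoint would give $3l\le2(1+\eps)l$ by (a). A nondegenerate Peano continuum without simple triods is an arc or a Jordan curve \cite[8.40(b)]{Na}.

Consider a subarc of length $l\le1$ whose endpoints have distance $c$. Its diameter is at most $\frac{l+c}2$, so (a) gives
\[
l\le\frac{1+\eps}{1-\eps}\,c.
\]
If $x$ were an endpoint of a component, this would imply $\Hm(E\cap B_r(x))\le\frac{1+\eps}{1-\eps}r<2\sigma r$ for small $r$, against (b). Thus all components are Jordan curves.

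Finally, suppose that two components have distance $s<1$. On each of them take a subarc of length $1-s$, centered at a point which realizes this distance. The union of the two subarcs has diameter at most $1$. By (a), $2(1-s)\le1+\eps$, and so $s\ge\frac{1-\eps}2>\frac25$.
\end{proof}

\section{An explicit counterexample for large $\eps$}

We finish by showing that $\eps$ has to vanish at least linearly as $\sigma\downarrow\frac12$.

\begin{proposition}\label{p:example}
Let $\frac12\le\sigma\le1$ and $\eps>2\sigma-1$. There are compact sets in $\R^2$ which satisfy {\rm(a)} and {\rm(b)} and consist of two disjoint arcs at arbitrarily small distance.
\end{proposition}

\begin{proof}
Choose $\lambda>0$ with $(1+\eps)(1-3\lambda)\ge2\sigma$. Let $\varphi:[0,3]\to\R$ be a sawtooth function, with teeth shrinking towards the endpoints, such that
\[
\sqrt{1+\varphi'^2}=1+\eps\quad\text{a.e.},\qquad|\varphi(u)|\le\lambda\min\{u,3-u\}.
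\]
Let $E$ be the union of its graph and of the translate of the graph by $(3+s,0)$, where $s>0$ is arbitrary. Projecting onto the first axis gives (a).

For (b), by symmetry it suffices to consider $x=(u,\varphi(u))$ with $u\le\frac32$. If $r\le u$, the ball $B_r(x)$ contains a subarc of length $2r$. If $u<r\le1$, it contains the graph over $[u,u+(1-3\lambda)r]$, whose length is at least $2\sigma r$.
\end{proof}

\end{document}
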